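\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{Th}{Theorem}
\theoremstyle{definition}
\newtheorem{nt}{Remark}

\newcommand{\Br}{\mathop{\rm Br}}
\newcommand{\Nrd}{\mathop{\rm Nrd}}
\newcommand{\Nm}{\mathop{\rm Nm}\nolimits}
\newcommand{\cores}{\mathop{\rm cor}\nolimits}
\newcommand{\inv}{\mathop{\rm inv}\nolimits}
\newcommand{\ind}{\mathop{\rm ind}}
\newcommand{\diag}{\mathop{\rm diag}}
\newcommand{\Gal}{\mathop{\rm Gal}}
\newcommand{\Spin}{\mathop{\rm Spin}\nolimits}
\newcommand{\oo}{{\cal O}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Fp}{{\mathbb F}_p}

\begin{document}

\title{Classical groups and reciprocity laws on algebraic surfaces over a finite field: injectivity of the Rost invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be the function field of a surface over a finite field of odd characteristic $p$. We prove that the Rost invariant over $F$ is injective for every simply connected classical group whose central simple algebra has index prime to $p$. Thus a torsor under such a group is determined by invariants in $\Q/\Z$ which are attached to the two-dimensional local fields of the surface and obey the reciprocity laws around points and along curves. In particular, the Hasse principle holds. The main step is a two-dimensional Hasse--Schilling theorem: for an algebra $A$ of any index prime to $p$, an element $\lambda$ is a reduced norm if and only if $(\lambda)\cup[A]=0$.
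\end{abstract}

\section{Introduction}

In this paper we show that the local symbols which enter the reciprocity laws on a surface form a complete system of invariants for torsors under the simply connected classical groups.

Let $X$ be a smooth projective irreducible surface over a finite field of characteristic $p$, and let $F$ be its function field. A point $x$, a curve $C\ni x$ and a branch of $C$ at $x$ define a two-dimensional local field $K\supset F$, and there is a local invariant $\inv_K : H^3(K,\Q/\Z(2))\to\Q/\Z$. On a product of three Kummer classes it is given by the two-dimensional tame symbol. D.~V.~Osipov~\cite{Os} realized this symbol by central extensions of the adelic group $GL_n({\mathbb A}_X)$, and expressed its reciprocity laws as splittings of these extensions.

For a global field, the reciprocity law is only one half of the noncommutative theory. The other half says that local data determine global objects. It includes the Hasse--Schilling theorem on reduced norms and the Hasse principle of Kneser, Harder and Chernousov for simply connected groups. We obtain this second half on $X$ for the classical groups.

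Let $G$ be an absolutely almost simple simply connected group over $F$. We call $G$ {\em tame classical} if it is one of the following groups, where $A$ is a central simple algebra:
\begin{itemize}
\item $SL_1(A)$ with $p\nmid\ind A$;
\item $SU(A,*)$ with $p\nmid 2\ind A$;
\item $Sp(A,*)$, or $\Spin(A,*)$ with $\deg A\ge 5$, where $p\ne 2$.
\end{itemize}
The group may be anisotropic and may be ramified along any curves. There is no bound on the index. In theorem~\ref{th2} we prove that the Rost invariant
$$
r_G \; : \; H^1(F,G)\longrightarrow H^3(F,\Q/\Z(2))
$$
of a tame classical group is injective. It follows that the map
\begin{equation}\label{main}
H^1(F,G)\longrightarrow\bigoplus_K\Q/\Z\,,\qquad \xi\longmapsto\bigl(\inv_K r_G(\xi_K)\bigr)_K
\end{equation}
is injective. Its values sum to zero around each point and along each curve.

For $G=SL_1(A)$ the statement is the exactness of
\begin{equation}\label{hs}
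A^*\stackrel{\Nrd}{\longrightarrow}F^*\stackrel{\cup[A]}{\longrightarrow}H^3(F,\Q/\Z(2))\,,
\end{equation}
see theorem~\ref{th1}. This is a strong form, for the field $F$, of Suslin's conjecture~\cite{Su} on the kernel of the second map (see~\cite{HW} for the status of this conjecture).

Merkurjev and Suslin~\cite{MS} proved~\eqref{hs} over any field when the index is square-free. Quasi-split groups not of type $E_8$ over fields of cohomological dimension $3$ are treated in~\cite[\S~5]{CTPS}. The same section contains an example of Merkurjev which shows that, for other groups, the bound on the cohomological dimension does not suffice. For function fields of curves over a {\em local} field, the Hasse principle and the injectivity of the Rost invariant for classical groups are due to Hu, Preeti, Parimala and Suresh~\cite{Hu,Pr,PPS,PS1,PS2}. These are the closest earlier results. For arbitrary index they use patching over a complete base, which is not available on $X$. For certain classical groups over function fields of curves over number fields see~\cite{PP}. We know of no earlier proof of~\eqref{hs}, or of the Hasse principle for unitary groups, for arbitrary index over $F$.

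Our proof of~\eqref{hs} has two steps. First we write down one polynomial with constant term $\lambda$ all of whose roots kill the ramification of $A$. Killing ramification on a surface goes back to Saltman~\cite{Sa}, and the plan of doing so by an extension from which $\lambda$ is a norm is taken from~\cite{PPS}. Then, for unramified $A$, we fibre the surface by the function $\lambda$ itself. This turns $\lambda$ into an element of a global field, where class field theory applies. The other groups are deduced by an induction on the index, in the manner of Bayer-Fluckiger and Parimala~\cite{BP}.

In \S~\ref{sec2} we list the known facts on local invariants and on the Rost invariant. In \S~\ref{sec3} we construct the polynomial at a crossing point of the ramification divisor. In \S~\ref{sec4} we globalize it and prove theorem~\ref{th1}. In \S~\ref{sec5} we prepare some formulas for hermitian matrices, and in \S~\ref{sec6} we prove theorem~\ref{th2}.

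\section{Reminder on local invariants and the Rost invariant}\label{sec2}

All fields have characteristic $p$. We write $H^3(F)$ for the prime-to-$p$ part of $H^3(F,\Q/\Z(2))$. By~\cite{MS}, its $n$-torsion is $H^3(F,\mu_n^{\otimes2})$. We write $(a)$ for the Kummer class of $a$, and $(\chi,a)=\chi\cup(a)$ for a character $\chi$. A Brauer class over a field is {\em unramified} if its residues at all discrete valuations vanish.

For a two-dimensional local field $K=k'((u))((t))$ with $k'$ finite, $\inv_K$ is the composite $H^3(K)\to\Br k'((u))\to\Q/\Z$. For $X$ and $F$ as in the introduction, the sequence
\begin{equation}\label{kato}
0\longrightarrow H^3(F)\longrightarrow\bigoplus_K\Q/\Z\longrightarrow\bigoplus_x\Q/\Z\ \oplus\ \bigoplus_C\Q/\Z
\end{equation}
is exact away from $p$. The last map takes sums around points and along curves. This is the cohomological Hasse principle for surfaces~\cite{CTSS,Ka}, combined with the description of the Brauer group of each global field $k(C)$.

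We will use the following properties of the Rost invariant; see~\cite[Part~II]{GMS} and~\cite[\S~31]{KMRT}.
\begin{itemize}
\item[(R1)] It commutes with field extensions. Let $L$ be an \'etale $F$-algebra. If $f:R_{L/F}H\to G$ has Dynkin index $1$ on each geometric simple factor, then $r_G\circ f_*=\cores_{L/F}\circ\, r_H$. The standard maps $SL_m\to SL_{m'}$, $Sp_{2m}\to Sp_{2m'}$, $Sp_{2m}\to SL_{2m}$, $\Spin_m\to\Spin_{m'}$ ($m\ge5$) and $SL_m\to\Spin_{2m}$ ($m\ge3$) have index $1$.
\item[(R2)] The bijection $H^1(F,{}_\xi G)\to H^1(F,G)$ given by twisting shifts the Rost invariant by $r_G(\xi)$; see~\cite[Lemme~7]{Gi2}.
\item[(R3)] On $H^1(F,SL_1(A))=F^*/\Nrd A^*$ the invariant is $\lambda\mapsto(\lambda)\cup[A]$, up to a factor prime to the order of $[A]$.
\item[(R4)] For $G=\Spin(q)$, a torsor with associated quadratic form $q'$ has invariant $e_3(q'-q)$, where $e_3$ is the Arason invariant. For $G=SU(h)$, where $h$ is a hermitian form over a quadratic extension, the same formula holds with the trace forms of the hermitian forms.
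\item[(R5)] Let $G=\Spin(A,*)$ and $\mu_2=\ker(G\to SO(A,*))$. The image of $(c)\in H^1(F,\mu_2)$ has invariant $(c)\cup[A]$; see~\cite{MPT}.
\end{itemize}
We also recall the following fact (see~\cite[\S~2.1]{BP}).
\begin{itemize}
\item[(O)] The kernel of $H^1(F,SO(A,*))\to H^1(F,O(A,*))$ is trivial if $A$ is split. Otherwise it has two elements, and the boundary map $\partial$ to $H^2(F,\mu_2)$ sends the nontrivial one to $[A]$.
\end{itemize}

\section{Some calculations at a crossing point}\label{sec3}

Let $n$ be a power of a prime $\ell\ne p$, and let $\kappa$ be a finite field with $|\kappa|>2n$. We put
$$
B=\kappa[[\pi,\delta]]\,,\qquad \Lambda=B[1/\pi\delta]\,.
$$
By purity, the cohomology of $\Lambda$ with coefficients in the twists of $\Z/n$ is a free module over the cohomology of $\kappa$, with basis $1,(\pi),(\delta),(\pi)\cup(\delta)$. In particular, it injects into the cohomology of the fraction field. We may replace $\pi,\delta$ by any basis $\theta,\eta$ of $\Lambda^*/B^*\simeq\Z^2$. If $\theta\in B$, then $\Lambda$ contains the local field $K=\kappa((\theta))$, and we obtain
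\begin{equation}\label{dec}
H^i(\Lambda,\mu_n^{\otimes j})=H^i(K,\mu_n^{\otimes j})\ \oplus\ H^{i-1}(K,\mu_n^{\otimes(j-1)})\cup(\eta)\,.
\end{equation}

We consider two cases. In the first case $\Lambda'=\Lambda$. In the second case $\ell=2$ and $\Lambda'=\Lambda[T]/(T^2-z)$ with $z\in B^*\cup\pi B^*$. Let $\alpha\in\Br\Lambda'$ be killed by $n$. In the second case we assume that $\cores_{\Lambda'/\Lambda}\alpha=0$.

For an element $\lambda=u\pi^a\delta^b$ with $u\in B^*$ and $a,b>0$ we put
$$
e=\gcd(a,b)\,,\qquad \theta=\pi^{a/e}\delta^{b/e}\,,\qquad \lambda_0=\bar u\,\theta^e\,,
$$
where $\bar u\in\kappa^*$ is the residue of $u$.

\begin{prop}\label{local}
Suppose that $(\lambda)\cup\alpha=0$. Replace $\lambda$ by $\lambda^{1+sn}$, where $s$ is any sufficiently large integer. Then for every positive $d$ divisible by $2ne$ there is a polynomial
\begin{equation}\label{Q}
Q(T)=T^d+\sum_{0<i<e}c_i\,\theta^i\,T^{d-id/e}+\lambda_0\,,\qquad c_i\in\kappa\,,
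\end{equation}
with the following property. Let $(E,v)$ be a complete discretely valued field, and let $\Lambda'\to E$ be a homomorphism which induces a local homomorphism $B\to\oo_E$. If there is $\mu\in E$ with
$$
d\,v(\mu)=v(\lambda)<v(Q(\mu))\,,
$$
then $\alpha_E$ has zero residue at $v$.
\end{prop}

\begin{proof}
{\em Step 1. Reduction to a character of a local field.} We put $K=\kappa((\theta))$ and complete $\theta$ to a basis $\theta,\eta$ of $\Lambda^*/B^*$. If $z$ is a square, then $\alpha=(\alpha_1,-\alpha_1)$, and we are reduced to the first case. Otherwise $\Lambda'$ is a ring of the same form as $\Lambda$, and after multiplying $z$ by a square we have $z\in K^*\eta$ or $z\in K^*$. We put
$$
(K',\eta')=(K,\eta),\qquad (K,\sqrt z),\qquad (K(\sqrt z),\eta)
$$
when $\Lambda'=\Lambda$, $z\in K^*\eta$, $z\in K^*$ respectively. A uniformizer $\theta'$ of $K'$ and the element $\eta'$ form a basis for $\Lambda'$. By~\eqref{dec},
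\begin{equation}\label{al}
\alpha=(\chi_0,\theta')+(\chi,\eta')\,,
\end{equation}
where $\chi_0,\chi\in H^1(K',\Z/n)$ and $\chi_0$ is unramified.

We call an extension $L/K$ {\em admissible} if $[L:K]$ divides $n$ and $\chi$ vanishes over $L\otimes_KK'$. We claim that $\lambda_0$ is a product of norms from admissible extensions.

Let $K'=K$. The element $\lambda/\lambda_0$ is an $n$-th power. So the hypothesis and~\eqref{dec} give $(\chi,\lambda_0)=0$, and $\lambda_0$ is a norm from the cyclic extension defined by $\chi$.

Let $K'\ne K$. Then $\eta'\in\Lambda$, and $\cores\alpha=0$ gives $\cores_{K'/K}\chi=0$ by~\eqref{dec}. By the formula for the transfer, the cyclic extension $M/K'$ defined by $\chi$ is Galois over $K$, and every $\sigma\in\Gal(M/K)\setminus\Gal(M/K')$ has order $2$. The fields $M^\sigma$ are admissible. These elements $\sigma$ generate $\Gal(M/K)$. By local class field theory, the norm groups of the fields $M^\sigma$ generate $K^*$. This proves the claim.

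\smallskip
{\em Step 2. Monomials.} We call an element of $\bar K^*$ a {\em monomial} if some power of it with exponent prime to $p$ lies in $\theta^\Z$. Two monomials of equal valuation differ by a factor from $\bar\kappa^*$. An admissible field is tamely ramified, so $L=\kappa_L((\varpi))$ with $\varpi^\epsilon=c'\theta$, where $c'\in\kappa_L^*$ and $\epsilon\mid n$. The group $L^*$ is the direct product of its monomials $\kappa_L^*\varpi^\Z$ and its principal units, and the norm respects this decomposition. Hence $\lambda_0$ is a product of norms of monomials $c\varpi^m$.

For each admissible $L$, the element $\lambda_0^n$ is the norm of a monomial of positive valuation. So after the passage to $\lambda^{1+sn}$ we may assume that all the exponents $m$ are at least $2$.

We call $c\in\kappa_L^*$ {\em good} if $K(c\varpi)=L$. This holds when $c^\epsilon c'$ generates $\kappa_L$ over $\kappa$. Since $[\kappa_L:\kappa]$ is a power of $\ell$, at most $|\kappa_L^*|/|\kappa|$ elements of $\kappa_L^*$ fail to generate. As $|\kappa|>2n$, more than half of all $c$ are good. Hence every $c$ is a product of two good elements, and so of any number $m\ge2$ of them. We obtain
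$$
\lambda_0=\prod_j\Nm_{L_j/K}(\mu_j)\,,
$$
where each $L_j=K(\mu_j)$ is admissible and $\mu_j$ is a monomial uniformizer of $L_j$.

\smallskip
{\em Step 3. The polynomial.} Let $\epsilon_j$ and $f_j$ be the ramification index and the residue degree of $L_j/K$. Then $\sum f_j=e$. We put
$$
m_j=\frac{d}{e\epsilon_j}\,,\qquad Q(T)=\prod_j\Nm_{L_j/K}(T^{m_j}+\mu_j)\,.
$$
This polynomial is monic of degree $d$, and $Q(0)=\lambda_0$. The coefficient of $T^{d-i}$ lies in $K$ and is a sum of monomials with the valuation of $\theta^{ie/d}$. Therefore $Q$ has the form~\eqref{Q}.

Let $E$ and $\mu$ be as in the statement. We extend $v$ to $\bar E$. For each conjugate $\mu_j'$ of $\mu_j$ we have $v(\mu^{m_j})=v(\mu_j')$, and the sum of all these valuations is $v(\lambda)$. Since $v(Q(\mu))>v(\lambda)$, one of the quotients $w=-\mu^{m_j}/\mu_j'$ is a principal unit. A power of $w$ with exponent prime to $p$ lies in $E$. By Hensel's lemma $w\in E$, and hence $\mu_j'\in E$.

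Thus $E$ contains a copy of $L_j$, and $\chi_E=0$. By~\eqref{al}, the residue of $\alpha_E$ is $v(\theta')\chi_0$. It vanishes because $v(\theta)=d\,v(\mu)/e$ is divisible by $2n$.
\end{proof}

\section{Reduced norms}\label{sec4}

Let $F$ be a field of transcendence degree $2$ over $\Fp$. We consider a field $Z\supset F$ and a class $\alpha\in\Br Z$ of one of two kinds:
\begin{itemize}
\item[(a)] $Z=F$, and the order of $\alpha$ is prime to $p$;
\item[(b)] $[Z:F]=2$, $p\ne2$, the order of $\alpha$ is a power of $2$, and $\cores_{Z/F}\alpha=0$.
\end{itemize}
Let $N_\alpha(F)\subset F^*$ be the subgroup generated by the norms from all finite extensions $E/F$ such that $\alpha$ vanishes over $Z\otimes_FE$. In case (a) it is the group of reduced norms of any algebra of class $\alpha$.

We have $\Nm_{E/F}N_\alpha(E)\subset N_\alpha(F)\subset N_\alpha(E)$ for each finite extension $E/F$. If $Z\otimes_FE=E\times E$, then $\alpha$ becomes $(\alpha_1,-\alpha_1)$, and we are in case (a) over $E$. The groups $E^*/N_\alpha(E)$ are killed by
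$$
n=[Z:F]\cdot\ind\alpha\,.
$$

In the next two propositions $F$ is finitely generated and $n$ is a power of a prime $\ell$. To prove that an element lies in $N_\alpha(F)$, we may then replace $F$ by any extension of degree prime to $\ell$.

\begin{prop}\label{kill}
Suppose that $F$ contains a finite field with more than $2n$ elements. Let $\lambda\in F^*$ satisfy $(\lambda)\cup\alpha=0$ in $H^3(Z)$. Then, modulo $F^{*n}$, the element $\lambda$ is a product of norms from finite extensions $E/F$ such that $\alpha$ is unramified over each factor of $Z\otimes_FE$.
\end{prop}

\begin{proof}
We choose a smooth projective model $X$ of $F$ and a divisor $R=\bigcup R_i$ with strict normal crossings outside which $\lambda$ is invertible, $Z/F$ is \'etale and $\alpha$ is unramified. We blow up the points where two components of the branch curve of $Z/F$ meet. Then the branch curve is smooth, and so is the normalization $X'$ of $X$ in $Z$.

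Let $x'\in X'$ lie over a point, closed or not, which belongs to exactly one $R_i$. Let $\pi'$ be a local equation of the reduced preimage of $R_i$. By purity, over $\hat\oo_{x'}[1/\pi']$ we have
\begin{equation}\label{smooth}
\alpha=\alpha_0+(\chi,\pi')\,,
\end{equation}
where $\alpha_0$ and $\chi$ are defined over $\hat\oo_{x'}$. The character $\chi$ comes from the residue of $\alpha$ along this preimage. By Chebotarev's theorem, there is a closed point $y_i\in R_i$, lying on no other component, such that $\chi=0$ at all points over $y_i$. At these points also $\alpha_0=0$, because the residue fields are finite.

\smallskip
{\em Step 1. An affine chart.} The line bundles on $R$ of degree zero on every component form a finite group. Hence some power of any line bundle on $R$ has a rational section whose divisor is supported at the points $y_i$.

We apply this to an ample bundle and lift a high power of the section to $X$. The complement of its zeros is an affine open set $U$ with $R\setminus U=\{y_i\}$.

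Next we apply it to $\oo_X(-R)$. We find $m>0$ and a section $g$ of $\oo_U(-mR)$ which generates this sheaf along $R\cap U$. We replace $U$ by the affine open set where $g$ generates; this does not change $R\cap U$. After multiplying $\lambda$ by a large power of $g^n$, we have
$$
\mathop{\rm div}(\lambda)|_U=\sum a_iR_i\,,\qquad a_i>0\quad\mbox{for all } i\,.
$$
We replace $\lambda$ by $\lambda^{1+sn}$, with $s$ so large that proposition~\ref{local} applies at every crossing point of $R$. We fix $d>0$ divisible by all the numbers $2na_i$. Let $Q_x=\sum_jq_{x,j}T^{d-j}$ be the polynomial of degree $d$ given by that proposition at a crossing point $x$.

\smallskip
{\em Step 2. The global polynomial.} We consider the invertible ideals
$$
I_j=\oo_U\Bigl(-\sum_i\lceil ja_i/d\,\rceil R_i\Bigr)\,,\qquad 0<j\le d\,.
$$
By~\eqref{Q}, we have $q_{x,j}\in I_j\hat\oo_x$. Since $U$ is affine, for $0<j<d$ there are sections $b_j\in I_j(U)$ such that
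\begin{equation}\label{cong}
b_j\equiv q_{x,j}\pmod{{\mathfrak m}_xI_j\hat\oo_x}\qquad\mbox{for all crossing points }x\,.
\end{equation}
The element $b_d=\lambda$ also satisfies~\eqref{cong}. We put
$$
P(T)=T^d+b_1T^{d-1}+\ldots+b_{d-1}T+\lambda\,.
$$
As $d$ is even, $\lambda$ is a product of norms $\Nm_{F(\mu)/F}(\mu)$ of roots $\mu$ of $P$.

\smallskip
{\em Step 3. The residues.} Let $\mu$ be a root of $P$. Let $v$ be a discrete valuation, with value group $\Z$, of a factor of $Z\otimes_FF(\mu)$, and let $x$ be its centre on $X$. We show that $\alpha$ has no residue at $v$.

This is clear if $x\notin R$ or $x=y_i$. So let $x\in R\cap U$. Then $v(b_j)\ge jv(\lambda)/d$ for all $j$. The Newton polygon of $P$ is therefore a single segment, and
$$
d\,v(\mu)=v(\lambda)\,.
$$
Suppose that $x$ lies on exactly one component $R_i$, with local equation $\pi$. Then $v(\pi)=d\,v(\mu)/a_i$ is divisible by $2n$. So $n$ divides $v(\pi')$, and the residue vanishes by~\eqref{smooth}.

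Suppose that $x$ is a crossing point. By~\eqref{cong}, the element $Q_x(\mu)=Q_x(\mu)-P(\mu)$ of the completion has valuation greater than $v(\lambda)$. The residue vanishes by proposition~\ref{local}.
\end{proof}

\begin{prop}\label{unr}
If $\alpha$ is unramified over $Z$, then $N_\alpha(F)=F^*$.
\end{prop}

\begin{proof}
Let $\lambda\in F^*$, and let $k\subset k'$ be the constant fields of $F$ and $Z$. We choose a smooth model $U$ of $F$ on which $\lambda$ is invertible and $Z$ defines a finite \'etale cover $U'$. After a constant extension of large degree prime to $\ell$, the surface $U'$ has a $k'$-point $x'$, by the Lang--Weil estimate. Let $s,t$ be local parameters at its image in $U$.

It suffices to show that each of the two functions $f=s/t$ and $f=\lambda s/t$ lies in $N_\alpha(F)$. The exceptional curve of the blow-up at $x'$ has function field $k'(f)$. Therefore $Z$ is the function field of a regular projective curve over $k'(f)$ with a rational point. We replace $F$ by $F(f^{1/p^m})$ with $m$ large, and put $K=k(f^{1/p^m})$ and $K'=k'K$. Now $Z=K'(C)$, where $C$ is a smooth projective geometrically connected curve with a $K'$-point.

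The class $\alpha$ extends to a regular proper model of $C$. Over the ring of integers of a completion $K'_w$ such a model has trivial Brauer group~\cite[Th.~3.1]{Gr}. So $\alpha$ vanishes on $C\otimes K'_w$ for every place $w$.

Let $J$ be the Jacobian of $C$. The rational point gives a decomposition $\Br C=\Br K'\oplus H^1(K',J)$, compatible with field extensions. The first component of $\alpha$ is locally trivial, hence zero. The second component is a $J$-torsor with points over all completions. Let $Y$ be its Weil restriction to $K$. This variety is smooth and geometrically irreducible, and it has points over all completions of $K$. If $Y(K_1)\ne\emptyset$ for a finite separable extension $K_1/K$, then $\alpha$ vanishes over $Z\otimes_KK_1$, and so
\begin{equation}\label{const}
\Nm_{K_1/K}K_1^*\subset N_\alpha(F)\,.
\end{equation}

It remains to see that these norm groups generate $K^*$. This is a case of the norm principle of Kato and Saito~\cite{KS}; we give a short argument. We fix a finite Galois extension $K_1/K$ with $Y(K_1)\ne\emptyset$. Let $S$ be a finite set of places outside which $K_1$ is unramified and $f$ is a unit. We enlarge $S$ so that every conjugacy class of $\Gal(K_1/K)$ is the Frobenius class of an unramified place in $S$.

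By Moret-Bailly's theorem~\cite[Th.~1.3]{MB}, a smooth geometrically irreducible variety with points over $K_v$ for all $v\in S$ has a point over a finite extension totally split at $S$. Let $K_2$ be the Galois closure of such an extension for $Y$. Then $K_1\cap K_2=K$. The element $f$ is a local norm from $K_2$ at the places of $S$, and the norm of a local unit from $K_1$ at the other places.

The multinorm principle holds for two linearly disjoint Galois extensions of a global field~\cite{PR}. Therefore $f\in\Nm K_1^*\cdot\Nm K_2^*$, and~\eqref{const} gives $f\in N_\alpha(F)$.
\end{proof}

\begin{Th}[Norm theorem]\label{th1}
Let $F$ be any field of transcendence degree $2$ over $\Fp$, and let $(Z,\alpha)$ be of kind (a) or (b). Then
$$
N_\alpha(F)=\{\lambda\in F^*\ :\ (\lambda)\cup\alpha=0\ \mbox{ in }H^3(Z)\}\,.
$$
In particular, sequence~\eqref{hs} is exact for every central simple $F$-algebra $A$ of index prime to $p$.
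\end{Th}

\begin{proof}
The inclusion $\subset$ follows from the projection formula. For the converse we may assume that $F$ is finitely generated, because the data and the vanishing of the cup product descend to such a subfield.

In case (a) it suffices to show, for each prime $\ell\mid n$, that $\lambda\in N_\alpha(E)$ for some extension $E$ of degree prime to $\ell$. We can choose $E$ to split the other primary components of $\alpha$. So in both cases we may assume that $n$ is a power of $\ell$, and then that the constant field has more than $2n$ elements.

By proposition~\ref{kill}, $\lambda$ is the product of an $n$-th power and of norms from fields $E$ over which $\alpha$ is unramified. By proposition~\ref{unr}, $N_\alpha(E)=E^*$ for these fields. Hence $\lambda\in N_\alpha(F)$.
\end{proof}

\section{Some calculations with hermitian matrices}\label{sec5}

Let $p\ne2$. We call a field {\em special} if it is perfect, has transcendence degree $2$ over $\Fp$, and has a pro-$2$ absolute Galois group. In this section $F$ is special. Its finite extensions are special, and they are towers of quadratic extensions. The field $F$ is $C_3$ and has cohomological dimension at most $3$. So quadratic forms of dimension greater than $8$ are isotropic, $I^4F=0$, and $e_3:I^3F\to H^3(F,\Z/2)$ is an isomorphism.

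Let $A$ be an algebra of even degree with an $F$-linear involution $*$. Its centre is $F$ if $*$ is orthogonal or symplectic, and a quadratic \'etale algebra $Z$ if $*$ is unitary. All hermitian and skew-hermitian matrices over $A$ are assumed invertible. We write $H$ for a hyperbolic matrix $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ of any even size. Permutation matrices have reduced norm $1$, because the degree is even.

Let $L=F(\sqrt a)$ be a quadratic extension. We extend $*$ to $A\otimes L$ by $L$-linearity. For a matrix $g=g_0+g_1\sqrt a$ and a hermitian matrix $S'=S_0+S_1\sqrt a$ over $A\otimes L$ we put
$$
\iota(g)=\begin{pmatrix}g_0&ag_1\\g_1&g_0\end{pmatrix},\qquad
t(S')=H\,\iota(S')=\begin{pmatrix}S_1&S_0\\S_0&aS_1\end{pmatrix}.
$$
The matrix $t(S')$ is the Scharlau transfer of $S'$. We have
\begin{equation}\label{t}
t(g^*S'g)=\iota(g)^*\,t(S')\,\iota(g)\,,\qquad \Nrd t(S')=\Nm_{L/F}\Nrd S'\,.
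\end{equation}

Suppose that $*$ is unitary. A {\em pair} $(S,z)$ consists of a hermitian matrix $S$ of even size and an element $z\in Z^*$ with $\Nrd S=\Nm_{Z/F}z$. We declare $(S,z)\sim(g^*Sg,\,z\Nrd g)$ for invertible $g$. The classes of pairs of a given size form the set $H^1(F,SU(H))$, see~\cite[(29.18)]{KMRT}. A pair is {\em split} if it is equivalent to $(H,1)$. We write $r(S,z)$ for the Rost invariant. By (R1), it is additive with respect to $(S,z)\perp(S_1,z_1)=(S\perp S_1,zz_1)$.

Let $Z$ be a field. Over $Z$ the group $SU(H)$ becomes a special linear group over $A$, and
\begin{equation}\label{overZ}
(S,z)\ \mbox{ becomes the class of }z^{\pm1}\mbox{ in }Z^*/\Nrd A^*\,.
\end{equation}
By a theorem of Merkurjev~\cite[Prop.~6.1]{Me}, every hermitian matrix $S$ satisfies
\begin{equation}\label{mer}
\Nrd U(S)=\{c/\bar c\ :\ c\in\Nrd A^*\}\,.
\end{equation}
Together with Witt cancellation, this shows that a pair is split as soon as its sum with a split pair is split.

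For a pair over $A\otimes L$ we put $t(S',z')=(t(S'),\Nm_{Z\otimes L/Z}z')$. If $S_0$ has entries in $A$, then $t(S_0)=g^*Hg$ with $g=\diag(1,S_0)$. Therefore
\begin{equation}\label{res}
(t(S_0),\Nrd S_0)\ \mbox{ is split.}
\end{equation}
The map $t$ on pairs is induced by the embedding $\iota$ of $R_{L/F}SU(H)_L$ into $SU(t(H))$. It takes split pairs to split pairs, and (R1) gives
\begin{equation}\label{cor}
r(t(x'))=\cores_{L/F}r(x')\,.
\end{equation}

Now suppose that $*$ is orthogonal or symplectic, and let $Z=F(\sqrt b)$ be a quadratic extension. We give $A\otimes Z$ the unitary involution which extends $*$. To a hermitian matrix $S'=S_0+S_1\sqrt b$ over $A\otimes Z$ we attach the skew-hermitian matrix
$$
t^-(S')=\begin{pmatrix}S_1&S_0\\-S_0&-bS_1\end{pmatrix}
$$
over $A$. As with $t$, it is the matrix of the coefficient of $\sqrt b$ in the form defined by $S'$. It is hyperbolic if $S'$ is hyperbolic, and also if $S'$ has entries in $A$.

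The next statement is a variant of~\cite[Th.~3.3]{BST}.

\begin{prop}\label{desc}
Let $A$ be a division algebra and $Z=F(\sqrt b)$.
\begin{enumerate}
\item Let $*$ be unitary with centre $Z$, and let $L=F(\sqrt a)\ne Z$. A hermitian matrix of even size which becomes hyperbolic over $F(\sqrt{ab})$ is congruent to some $t(S')$.
\item Let $*$ be orthogonal or symplectic. A skew-hermitian matrix of even size which becomes hyperbolic over $Z$ is congruent to some $t^-(S')$.
\end{enumerate}
\end{prop}

\begin{proof}
The hyperbolic plane is $t(1)$, respectively $t^-(1)$. So we may assume that the form $(V,h)$ is anisotropic. Let $c=ab$ in the first case and $c=b$ in the second. A Lagrangian submodule of $V\oplus V\sqrt c$ meets $V$ trivially, so it is a graph $\{\rho v+v\sqrt c\}$. Its stability under $\sqrt c$ gives $\rho^2=c$, and its isotropy shows that $\rho$ is skew-adjoint.

In the first case we replace $\rho$ by $\rho/\sqrt b$, which is self-adjoint and has square $a$. Now $\rho$ makes $V$ a module over the simple algebra $A\otimes L$, respectively $A\otimes Z$. This module is free, since $\dim_AV$ is even. The required hermitian form is $h(v,\rho w)+h(v,w)\sqrt a$, respectively $h(v,\rho w)+h(v,w)\sqrt b$.
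\end{proof}

\begin{prop}\label{real}
Let $\alpha=[A]$, and let $Z=F(\sqrt b)$ be a field, equal to the centre of $A$ if $*$ is unitary. If $*$ is not unitary, we regard pairs as pairs over $A\otimes Z$.
\begin{enumerate}
\item Let $*$ be unitary or orthogonal. Every element of $N_\alpha(F)$ is the reduced norm of a hermitian matrix of even size over $A$.
\item Let $*$ be unitary or orthogonal. For every $\beta\in H^2(F,\Z/2)$ there is a pair $(S,1)$ such that $S$ has entries in $A$ and $r(S,1)=(b)\cup\beta$.
\item Let $*$ be symplectic. For every $c\in F^*$ there is a pair $(S,z)$ such that $S$ has entries in $A$ and $r(S,z)=(c)\cup\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
1. Over each finite extension $E$, the reduced norms of hermitian matrices form a subgroup of $E^*$. By~\eqref{t}, these subgroups are preserved by norms in quadratic extensions, and hence by all norms. If $A\otimes E$ is split, the subgroup is $E^*$. We make the size even by adding $\langle1\rangle$.

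2. The classes $\beta$ in question form a subgroup. By~\eqref{t} and~\eqref{cor}, these subgroups are preserved by corestrictions.

Over a perfect field of cohomological dimension at most $3$, the group $K_2$ is generated by norms from the finite extensions over which a given homogeneous space of a connected linear group has a point~\cite{ILA}. We apply this to the Severi--Brauer variety of $A$, or to its Weil restriction to $F$. Since $K_2(F)/2=H^2(F,\Z/2)$, it suffices to treat $\beta=(f)\cup(g)$ over a field $E$ for which $A\otimes E$ is split.

If $b$ is a square in $E$, there is nothing to prove. Otherwise we take the matrix $S$ which corresponds, under Morita equivalence, to the sum of $\langle1,-f,-g,fg\rangle$ and a hyperbolic form. Its discriminant is trivial, so after a congruence $\Nrd S=1$. By (R4), $r(S,1)=(b)\cup(f)\cup(g)$.

3. By (R1) for $Sp(H)\subset SU(H)$, it suffices to realize $(c)\cup\alpha$ as the Rost invariant of an $Sp(H)$-torsor. The elements $c$ for which this is possible form a subgroup which contains the squares. By (R1) for $\iota$, these subgroups are preserved by norms. If $\alpha$ is the class of a quaternion algebra $D$, the subgroup is $F^*$, by (R1) and (R3) for $SL_1(D)\subset Sp(H)$.

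In general, by Merkurjev's theorem, $\alpha$ is the Clifford invariant of an anisotropic form $\varphi\in I^2F$. We use induction on $\dim\varphi$. The case $\dim\varphi\le4$ has just been treated. If $\dim\varphi\ge6$, then $\varphi\perp-c\varphi$ is isotropic, so $c=\varphi(v)/\varphi(w)$. If $v$ and $w$ are proportional, then $c$ is a square. Otherwise the restriction of $\varphi$ to their span is similar to the norm form of a quadratic extension $L$. Then $c\in\Nm_{L/F}L^*$ and $\varphi_L$ is isotropic, so the inductive hypothesis applies over $L$.
\end{proof}

\section{Classical groups}\label{sec6}

\begin{prop}\label{unit}
Let $F$ be special, and let $A$ be a central simple algebra with a unitary involution over a quadratic extension $Z=F(\sqrt b)$. Then the Rost invariant of $SU(A,*)$ has trivial kernel.
\end{prop}

\begin{proof}
We use induction on $\ind A$, over all special fields at once. If $A$ is split, a torsor is determined by its hermitian form, and hence by the trace form of the latter. In this case the assertion follows from (R4) and the injectivity of $e_3$.

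Let $\ind A>1$. The embedding $SU(\langle1\rangle)\subset SU(\langle1,-1\rangle)$ preserves the Rost invariant. It has trivial kernel on $H^1$, by Witt cancellation and~\eqref{mer}. By Morita equivalence we may therefore assume that $A$ is a division algebra. We have to show that a pair $x=(S,z)$ with $r(x)=0$ is split. We may assume that its size is divisible by $4$.

A symmetric element of $A\setminus F$ generates a field which contains a quadratic extension $L=F(\sqrt a)\ne Z$. We put $L'=F(\sqrt{ab})$ and $M=ZL$. The algebra
$$
A_M=A\otimes_ZM=A\otimes_FL=A\otimes_FL'
$$
has smaller index than $A$, because $M\subset A$. So the inductive hypothesis applies over $L$ and over $L'$. In particular, $x_{L'}$ is split. By proposition~\ref{desc}, we may assume that $S=t(S')$. We put $d=\Nrd S'\in L^*$.

\smallskip
{\em Step 1. We can arrange that $z=d$.} We compute $x_{L'}$. The involution of $A\otimes_FL'$ sends $\rho=\sqrt a$ to $-\rho$. With this involution,
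$$
g^*\,t(S')\,g=g_1^*\,H\,g_1\,,\qquad\mbox{where}\quad
g=\begin{pmatrix}\rho&-\rho\\1&1\end{pmatrix},\quad
g_1=\begin{pmatrix}2\rho S'&0\\0&1\end{pmatrix}.
$$
Since $\Nrd g_1=d\Nrd g$, we get $x_{L'}\sim(H,z/d)$.

Let $\sigma_Z$ and $\sigma_L$ be the nontrivial automorphisms of $M$ over $Z$ and over $L$. As $x_{L'}$ is split, formula~\eqref{mer} gives $z/d=c/\sigma_Z\sigma_L(c)$ with $c\in\Nrd A_M^*$. The element $\sigma_L(c)$ is also a reduced norm, say of a matrix $g_2$ of the same size as $S'$.

We return to the involution of $A\otimes_FL$ and replace $S'$ by $g_2^*S'g_2$. By~\eqref{t}, the class of $x$ is unchanged if we multiply $z$ by $\Nm_{M/Z}\sigma_L(c)$. At the same time $d$ is multiplied by $\Nm_{M/L}\sigma_L(c)$. So $z/d$ is multiplied by $\sigma_Z\sigma_L(c)/c$, and now $z=d\in Z\cap L=F$.

\smallskip
{\em Step 2. We can arrange that $z=d=1$.} By~\eqref{overZ} and (R3), the equality $r(x)_Z=0$ means that $(d)\cup[A]=0$. By theorem~\ref{th1} in case (b) and proposition~\ref{real}(1), we have $d^{-1}=\Nrd S_0$ for a hermitian matrix $S_0$ of even size over $A$. We add to $x$ the pair $(t(S_0),d^{-1})$, which is split by~\eqref{res}. After this, $x=t(x')$ for a pair $x'=(S',1)$ over $L$.

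\smallskip
{\em Step 3. We correct the invariant of $x'$.} By~\eqref{overZ}, the class $r(x')$ vanishes over $M$. So it lies in $H^3(L,\Z/2)$. Its corestriction is zero by~\eqref{cor}. Therefore $r(x')=e_3(q)_L$ for some $q\in I^3F$, and $q_M=0$.

The Witt kernel of the biquadratic extension $M/F$ is generated by $\langle1,-b\rangle$ and $\langle1,-a\rangle$, see~\cite[Ch.~VII, \S~4]{La}. So $q=\langle1,-b\rangle q_1+\langle1,-a\rangle q_2$. The forms $q_i$ have even dimension, because $q$ has trivial discriminant. Let $d_i$ be their signed discriminants. The Clifford invariant of $q$ is trivial, so $(b)\cup(d_1)=(a)\cup(d_2)$, and the two corresponding Pfister forms are isometric. We may thus replace $q_1$ by $q_1-\langle1,-d_1\rangle$ and $q_2$ by $q_2+\langle1,-d_2\rangle$. Now $q_i\in I^2F$, and hence
$$
r(x')=\bigl((b)\cup\beta\bigr)_L\qquad\mbox{for some }\beta\in H^2(F,\Z/2)\,.
$$

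By proposition~\ref{real}(2), there is a pair $y=(S_2,1)$ over $F$ with $r(y)=(b)\cup\beta$. Then $r(x'\perp y_L)=0$, so $x'\perp y_L$ is split by the inductive hypothesis. Hence $x\perp t(y_L)$ is split. The pair $t(y_L)$ is split by~\eqref{res}, and therefore $x$ is split.
\end{proof}

\begin{prop}\label{first}
Let $F$ be special, and let $G$ be $Sp(A,*)$, or $\Spin(A,*)$ with $\deg A\ge5$. Then $r_G$ has trivial kernel.
\end{prop}

\begin{proof}
Let $\alpha=[A]$, and let $h_0$ be the form which defines $G$. Let $\xi\in H^1(F,G)$ satisfy $r_G(\xi)=0$, and let $h$ be the form associated with $\xi$. We first prove that $h\simeq h_0$.

By (R1) and Witt cancellation, we may add $-h_0$ and hyperbolic planes to both forms. So we assume that $h_0$ is hyperbolic. The form $h$ becomes hyperbolic in a tower of quadratic extensions. Descending this tower, we may assume that it becomes hyperbolic over a quadratic extension $Z=F(\sqrt b)$.

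If $\alpha=0$, the claim is trivial in the symplectic case and follows from (R4) in the orthogonal case. So let $D\ne F$ be the division algebra of class $\alpha$. We give $D$ an orthogonal involution if $G$ is symplectic, and a symplectic involution if $G$ is a spin group. Then $h$ is a skew-hermitian form over $D$, and we may assume that its rank is divisible by $4$. By proposition~\ref{desc},
$$
h=t^-(S')\,,\qquad h_0=t^-(H)\,.
$$
Thus $h$ comes from the class of $S'$ in $H^1(F,U(H))$, where $U(H)$ is the unitary group over $D\otimes Z$. We put $d=\Nrd S'\in F^*$.

\smallskip
{\em The symplectic case.} We write $S'=g^*Hg$ over $\bar F$. As an automorphism of a $D$-module, $g$ has reduced norm $\Nm_{Z/F}\Nrd g=d$. Hence the embedding of $G$ into the special linear group over $D$ sends $\xi$ to $d^{\pm1}\in F^*/\Nrd D^*$. By (R1) and (R3), we obtain $(d)\cup\alpha=0$.

By theorem~\ref{th1} and proposition~\ref{real}(1), there is a hermitian matrix $S_0$ over $D$ such that $(S'\perp S_0,1)$ is a pair. By~\eqref{overZ}, its invariant vanishes over $Z$, so it has the form $(b)\cup\beta$. By proposition~\ref{real}(2), there is a hermitian matrix $S_2$ over $D$ with $r(S'\perp S_0\perp S_2,1)=0$. The matrix $S'\perp S_0\perp S_2$ is hyperbolic by proposition~\ref{unit}. We apply $t^-$ and see that $h$ is hyperbolic.

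\smallskip
{\em The orthogonal case.} Let $\zeta\in H^1(F,SO(h_0))$ be the image of $S'$. The preimage of $U(H)$ in $G$ is the pull-back, under $\Nrd$, of the squaring map of the norm one torus of $Z/F$. Therefore $\partial\zeta=(b)\cup(d)$. The image of $\xi$ in $H^1(F,SO(h_0))$ defines the same form $h$ and has zero boundary. By (O) and twisting, $(b)\cup(d)$ is $0$ or $\alpha$.

In the second case $D$ has standard generators $i,j$ with $i^2=b$ and $j^2=d$. We then add $\langle1,j\sqrt b\rangle$ to $S'$. This multiplies $d$ by $-bd$. It adds to $h$ only hyperbolic planes, because $t^-(j\sqrt b)=\langle j,-bj\rangle$ and $i^*ji=bj$. So in both cases we may assume that $d=\Nm_{Z/F}z$ for some $z\in Z^*$.

Let $\xi'\in H^1(F,G)$ be the image of the pair $x'=(S',z)$ under $SU(H)\to G$. The classes $\xi$ and $\xi'$ define the same form, and their images in $H^1(F,SO(h_0))$ have zero boundary. By (O), these images coincide. So $\xi$ and $\xi'$ differ by a class $(c)\in H^1(F,\mu_2)$. From (R1), (R2) and (R5) we get
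$$
r(x')=r_G(\xi')=(c)\cup\alpha\,.
$$
By proposition~\ref{real}(3), there is a pair $y=(S_2,z_2)$ such that $S_2$ has entries in $D$ and $r(x'\perp y)=0$. The matrix $S'\perp S_2$ is hyperbolic by proposition~\ref{unit}. We apply $t^-$ and see that $h$ is hyperbolic.

\smallskip
We return to the original group $G$, knowing that $h\simeq h_0$. For a symplectic group this means that $\xi$ is trivial. For a spin group, (O) shows that $\xi$ comes from a class $(c)\in H^1(F,\mu_2)$. By (R5) and theorem~\ref{th1}, $c$ is a product of norms from fields $E$ which split $A$.

Over such a field, $h_0$ corresponds to a quadratic form $q$ of dimension at least $5$. For every $\mu\in E^*$ the form $q\perp-\mu q$ is isotropic, so $\mu$ is a spinor norm. The norm of a spinor norm is a spinor norm: this is the norm principle of Gille and Merkurjev~\cite{Gi1,Me}, which applies because $SO(A,*)$ is a rational variety. Hence $c$ is a spinor norm over $F$, and $\xi$ is trivial.
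\end{proof}

\begin{Th}[Torsors are determined by local invariants]\label{th2}
Let $X$ be a smooth projective irreducible surface over a finite field, let $F$ be its function field, and let $G$ be a tame classical group over $F$.
\begin{itemize}
\item[1)] The Rost invariant $r_G:H^1(F,G)\to H^3(F)$ is injective.
\item[2)] The map~\eqref{main} is injective. The local invariants of a torsor sum to zero around each point of $X$ and along each curve on $X$.
\item[3)] Two $G$-torsors which are isomorphic over all two-dimensional local fields of $X$ are isomorphic over $F$. The same holds for the completions of $F$ along the curves on $X$.
\end{itemize}
\end{Th}

\begin{proof}
The order of $r_G$ divides $\ind A$ for $SL_1(A)$, and $4\ind A$ for the other groups~\cite{GMS}. So $r_G$ takes values in $H^3(F)$. Inner twists of $G$ by $G$-torsors are again tame classical. By (R2), for the first statement it suffices to prove that a class $\xi$ with $r_G(\xi)=0$ is trivial.

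For $SL_1(A)$ this is theorem~\ref{th1} together with (R3). For the other groups $p\ne2$. By a theorem of Black~\cite{Bl}, in characteristic different from $2$ a torsor under a simply connected classical group is trivial if it has a zero-cycle of degree one. So it suffices to show, for each prime $\ell$, that $\xi$ becomes trivial over a union of finite extensions of degree prime to $\ell$. Let $F_\ell$ be the fixed field of an $\ell$-Sylow subgroup of the absolute Galois group of $F$.

For $\ell=2$ the perfect closure of $F_2$ is special, and we apply propositions~\ref{unit} and~\ref{first}.

For odd $\ell$ the field $F_\ell$ has no quadratic extensions, and its Brauer group has no $2$-torsion. So the symplectic and spin groups have trivial $H^1$ over $F_\ell$. A special unitary group becomes $SL_1$ of an algebra of index prime to $p$, and we apply theorem~\ref{th1}. This proves the first statement.

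The second statement follows from the first one and sequence~\eqref{kato}. The third follows from the second, since each two-dimensional local field of $X$ contains the completion of $F$ along a curve.
\end{proof}

\begin{nt}
Let $G$ be a product of Weil restrictions of tame classical groups over finite separable extensions of $F$. By Shapiro's lemma and theorem~\ref{th2}, the map $H^1(F,G)\to\prod_vH^1(F_v,G)$ is injective, where $v$ runs over all divisorial valuations of $F$.
\end{nt}

\begin{nt}
We do not treat exceptional groups (including trialitarian $D_4$), algebras of index divisible by $p$, or involutions in characteristic $2$. Tameness is used in~\eqref{dec} and~\eqref{smooth}. The restriction to classical groups comes from \S~\ref{sec5}, where we add hyperbolic forms and take transfers.
\end{nt}

\end{document}
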